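# Global uniqueness for the metric, connection and potential of a linear wave equation on a globally hyperbolic spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the source-to-solution map outside a compact set $K$ determines a smooth linear wave system, up to the natural gauge, on any globally hyperbolic spacetime of dimension at least three. The only condition is that $K$ does not separate the far past from the far future. This condition is automatic if the Cauchy surfaces are non-compact, and it cannot be dropped. The metric, the connection and the matrix potential may all be unknown and time dependent. In particular, the Lorentzian Calderón problem has a unique solution for arbitrary compactly supported, globally hyperbolic perturbations of Minkowski space.

## 1. Introduction

### 1.1. Setting

A *spacetime* $(M,g)$ is a smooth, connected, time-oriented, globally hyperbolic Lorentzian manifold of dimension $1+n\ge3$ and signature $(-,+,\dots,+)$. We also write $g(\xi,\eta)$ for the inner product of covectors.

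A *wave operator* on a complex vector bundle $E\to M$ of rank $N$ is an operator that is locally of the form
$$P=-g^{\alpha\beta}\partial_\alpha\partial_\beta+B^\alpha\partial_\alpha+C,$$
with smooth $N\times N$ matrices $B^\alpha,C$. No symmetry is assumed. On the trivial bundle these are the operators $\Box_g+2A\cdot\nabla+Q$, where $\Box_g=-\operatorname{div}\nabla$, $A$ is a matrix valued one-form and $Q$ is a matrix potential.

Let $G$ be the retarded Green operator, so that $PGf=f$ and $\operatorname{supp}Gf\subset J^+(\operatorname{supp}f)$. The *source-to-solution map on an open set* $\mathcal O$ is
$$\mathcal Rf=(Gf)|_{\mathcal O},\qquad f\in C_c^\infty(\mathcal O;E).$$

### 1.2. Previous results

Filippas, Oksanen and Sarkkinen [FOS, Question 1.1] asked whether, for known $g$ and $A$, the source-to-solution map on $M\setminus K$ determines a potential $Q$ supported in the compact set $K$. Their main theorem answers yes under the following assumptions: $g$ is stationary, $A$ is time independent, $K$ lies over a non-trapping and strictly magnetic convex spatial domain, and a non-Abelian magnetic X-ray transform is injective.

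To our knowledge, the strongest other results for smooth time-dependent coefficients are these.

* **Known metric, compact support.** Filippas and Oksanen [FO] recover a scalar potential from the Cauchy data set of a compact domain, with Lipschitz stability. They assume that a causal diamond containing the domain is smoothly foliated by the light cones of a timelike curve that avoids the domain.
* **Known metric, lateral data.** Alexakis, Feizmohammadi and Oksanen [AFO1, AFO2] recover a scalar potential, and Gomes and Oksanen [GO] recover a connection and a matrix potential. These results need curvature bounds and further geometric assumptions.
* **Unknown metric.** Oksanen, Rakesh and Salo [ORS2], extending [ORS1], consider two globally hyperbolic metrics on $\mathbb R^{1+n}$ that are Minkowskian outside a compact cylinder. They show that equal Cauchy data sets imply isometry if one metric is $C^2$-close to the Minkowski metric, or more generally has a suitable family of caustic-free plane waves. Metrics analytic in time are treated in [E], and metrics with separable time dependence in [CJLT].

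### 1.3. New results

Let $P_j$ be wave operators on $E_j\to(M_j,g_j)$, and let $D_j\subset M_j$ be open. A *gauge equivalence* from $D_1$ to $D_2$ consists of a diffeomorphism $\Phi:D_1\to D_2$ and a smooth bundle isomorphism $U$ covering it, such that
$$\Phi^*g_2=\lambda g_1,\qquad P_1=\lambda\,U^{-1}P_2U \tag{1.1}$$
for some smooth $\lambda>0$. Here $(Uu)(\Phi(x))=U(x)u(x)$.

**Theorem 1.** *Let $\mathcal O$ be a connected open subset of both $M_1$ and $M_2$, over which the metrics, time orientations, bundles and operators coincide. Suppose that a smooth spacelike hypersurface $\Sigma\subset\mathcal O$ is a Cauchy surface of both spacetimes, and that $J_j^+(\Sigma)\subset\mathcal O$ for $j=1,2$. Put $D_j=I_j^+(\mathcal O)$.*

*Then $\mathcal R_1=\mathcal R_2$ on $\mathcal O$ if and only if there is a gauge equivalence $(\Phi,U)$ from $D_1$ to $D_2$ that is the identity over $\mathcal O$. If $(M_1,g_1)=(M_2,g_2)$, with the same inclusion of $\mathcal O$, then $\Phi=\mathrm{id}$.*

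For example, $\mathcal O$ may be the union of a late-time region and a thin tube around one observer. The coefficients may differ on a non-compact set. The region $I^+(\mathcal O)$ is optimal, since every wave $Gf$ is supported in it.

For the next result, let $g_1,g_2$ be spacetime metrics on one manifold $M$ that agree, together with their time orientations, outside a compact set $K$. Take a Cauchy temporal function $\mathsf t$ for $g_1$, and $T$ with $K\subset\{|\mathsf t|<T\}$. Call $K$ *non-separating* if $\{\mathsf t\ge T\}$ and $\{\mathsf t\le -T\}$ lie in the same component $\mathcal O_K$ of $M\setminus K$.

This holds whenever some inextendible causal curve avoids $K$. In particular, **it holds for every compact $K$ if the Cauchy surfaces are non-compact.**

**Theorem 2.** *Let $P_1,P_2$ be wave operators for $g_1,g_2$ on the same bundle, equal outside a non-separating compact set $K$. Assume one of the following.*

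*(i) The source-to-solution maps on $M\setminus K$ agree.*

*(ii) $K$ is a domain with piecewise smooth Lipschitz boundary, and $\mathcal C(P_1)\subset\mathcal C(P_2)$. Here $\mathcal C(P)=\{(u,\partial_\nu u)|_{\partial K}:u\in C^\infty(K),\ Pu=0\}$, and $\partial_\nu$ is a fixed transversal derivative.*

*Then there is a gauge equivalence $(\Phi,U)$ on all of $M$ that is the identity over $\mathcal O_K$. Moreover:*

*(a) If $g_1=g_2=g$ and $P_j=\Box_g+2A_j\cdot\nabla+Q_j$, then $\Phi=\mathrm{id}$, $A_1=U^{-1}A_2U-U^{-1}dU$ and $Q_1=U^{-1}P_2(U)$. If also $A_1=A_2$, then $Q_1=Q_2$.*

*(b) If $N=1$ and $P_j=\Box_{g_j}$, then $\Phi^*g_2=g_1$.*

*If the Cauchy surfaces are non-compact, the same conclusions hold, with $K$ replaced by $J_1^+(K)\cap J_1^-(K)$, under the following assumption instead.*

*(iii) The scattering operators agree: smooth solutions of $P_ju_j=0$ that agree for $\mathsf t\le-T$ also agree for $\mathsf t\ge T$.*

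In the setting of [FOS], a Killing orbit avoids $K$. So part (a) removes stationarity, time independence, convexity, non-trapping and X-ray injectivity from their main theorem, and Theorem 2 recovers $A$ and $g$ as well. For $n\geq2$, part (a) also removes the foliation from the uniqueness theorem [FO, Theorem 1.2], and part (b) removes the smallness assumption from [ORS2, Theorem 1.2].

On an ultrastatic background, lateral data on a finite time interval suffice.

**Theorem 3.** *Let $(X,h)$ be a complete connected Riemannian manifold of dimension $n\ge2$. Let $\Omega\subsetneq X$ be a compact smooth domain, and put $d=\max_\Omega\operatorname{dist}(\cdot,\partial\Omega)$. Let $P_j$ be wave operators on the trivial bundle over spacetimes $(\mathbb R\times X,g_j)$. Suppose that, outside a compact subset of $(-T,T)\times\operatorname{int}\Omega$, they equal $\partial_t^2-\Delta_h$ and $\partial_t$ is future directed.*

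*If the Dirichlet-to-Neumann maps on $(-T',T')\times\partial\Omega$ agree for some $T'>T+2d$, then there is a gauge equivalence on $\mathbb R\times X$ that is the identity outside $[-T,T]\times\Omega$. Conclusions (a) and (b) hold.*

Here the Dirichlet-to-Neumann map is identified with its graph: the set of lateral Cauchy data of smooth solutions on $(-T',T')\times\Omega$ that vanish near $t=-T'$.

**Proposition 4.** *For separating $K$, the answer to [FOS, Question 1.1] can be negative, even for a static metric and a time-independent unitary connection.*

We prove uniqueness only. We do not obtain the stability of [FO] or the formally determined statements of [FO, ORS2]. Our results also do not contain those of [AFO1, AFO2, GO], because we need the coefficients to agree at late times. For lateral data on general timelike cylinders, uniqueness is false [OS].

### 1.4. Method and credit

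We strip layers backward in time. At a latest point $p$ where the two systems might differ, we use waves that reach $p$ along an achronal null geodesic. Near $p$ such a wave has a smooth front and vanishes ahead of it, whatever caustics it forms elsewhere. We then use solutions of the equation as coordinates and as a frame near $p$. In this gauge, a weighted energy estimate in a small lens controls all the coefficients with no loss of derivatives.

The idea of estimating on one side of a front and integrating over its delay is due to Krishnan, Rakesh and Senapati [KRS], following Bukhgeim and Klibanov [BK]. Its use for two metrics with different fronts comes from [ORS2]. Sources on null cones are used in [FO], and earliest arrivals in [KLU]. Identifying points through values of solutions follows [LTU, LLS]. The choice of a spacelike touching point follows Choquet-Bruhat and Geroch [CG].

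What is new is the local uniqueness result for full systems (Proposition 4.2), and the argument that makes it applicable at every point without any foliation.

## 2. First-arrival waves

We use the following standard facts; see [ON, Chapters 10 and 14], [BS], [BGP, Chapter 3] and [B]. As usual, $y\le x$ means $x\in J^+(y)$, and $y\ll x$ means $x\in I^+(y)$.

* **(S1)** The relation $\le$ is closed, and $\partial J^-(p)=J^-(p)\setminus I^-(p)$. For compact $C,C'$ and a Cauchy surface $\Sigma$, the sets $J^+(C)\cap J^-(C')$ and $J^+(C)\cap J^-(\Sigma)$ are compact. Each end of an inextendible causal curve eventually stays outside any given compact set.
* **(S2)** Distinct points $y\le x$ are joined by a causal geodesic, which can be taken timelike if $y\ll x$. If $y\not\ll x$, every causal curve from $y$ to $x$ is a reparametrized unbroken null geodesic, and no interior point of it is conjugate to an endpoint.
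* **(S3)** There is a *Cauchy temporal function*: a smooth function with past-directed timelike gradient that runs from $-\infty$ to $\infty$ along every inextendible future-directed causal curve.
* **(S4)** The map $G:C_c^\infty\to C^\infty$ is continuous. It extends continuously to compactly supported distributions, with the same support property, and $GPu=u$ for such distributions $u$. A distributional solution of $Pu=0$ that vanishes in the past, or in the future, of a Cauchy surface is zero.

Call $(y,p)$ *regular* if $y\in\partial J^-(p)\setminus\{p\}$, there is exactly one null geodesic $\gamma:[0,1]\to M$ from $y$ to $p$, and its endpoints are not conjugate. In that case $J^+(y)\cap J^-(p)=\gamma([0,1])$ by (S2).

**Lemma 2.1.** *(a) If $y\in\partial J^-(p)\setminus\{p\}$ and $z$ is an interior point of a null geodesic from $y$ to $p$, then $(y,z)$ and $(z,p)$ are regular.*

*(b) Let $(y,p)$ be regular. For $(y',x)$ near $(y,p)$, let $\eta(y',x)\in T_{y'}M$ be the vector near $\dot\gamma(0)$ with $\exp\eta=x$, and put $\Gamma=\frac12g(\eta,\eta)$. Then, near $(y,p)$, the function $\Gamma$ is smooth, $y'\le x$ if and only if $\Gamma(y',x)\le0$, and the pairs with $\Gamma=0$ are regular.*

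*Proof.* (a) A second causal geodesic from $y$ to $z$, or from $z$ to $p$, would give a broken causal curve from $y$ to $p$. Both this and conjugacy are excluded by (S2).

(b) The inverse function theorem defines $\eta$ smoothly. We claim that, for $(y',x)$ close to $(y,p)$, every future-directed causal geodesic $[0,1]\to M$ from $y'$ to $x$ has initial velocity $\eta(y',x)$. Together with (S2), this gives all the assertions.

Let $\eta_k$ be the initial velocities of such geodesics, with endpoints converging to $(y,p)$. By (S1) the geodesics lie in one compact set $C$. Along a subsequence, $\eta_k/|\eta_k|$ converges to a causal vector $e$, where $|\cdot|$ is an auxiliary Riemannian norm. Choose $s>0$ with $\exp(se)\notin C$. Then $|\eta_k|<s$ for large $k$. So a further subsequence converges to the initial velocity of a causal geodesic from $y$ to $p$, and this must be $\dot\gamma(0)$. The claim follows. ∎

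By the first variation formula, $\nabla_{y'}\Gamma$ is minus the initial velocity of the connecting geodesic, and $\nabla_x\Gamma$ is its final velocity. For fixed $p$ we therefore have:

* **(R1)** The points $y$ with $(y,p)$ regular are open and dense in $\partial J^-(p)\setminus\{p\}$. Near each of them, $\partial J^-(p)$ is a smooth hypersurface with normal $\dot\gamma(0)$.
* **(R2)** As $y$ runs over a nonempty relatively open set of such points, the directions $\dot\gamma(1)$ include a nonempty open set of null directions at $p$. Indeed, for null $\xi$ near $\dot\gamma(1)$, the point $y'=\exp_p(-\xi)$ is near $y$ and satisfies $\Gamma(y',p)=0$.

Let $(y,p)$ be regular, and let $\mu$ be a short future-directed timelike curve with $\mu(0)=y$. Define
$$\tau(x)=\sup\{c:\mu(c)\le x\},\qquad\sup\emptyset=-\infty.$$
For small $|c|$ we have, globally on $M$,
$$\{\tau\ge c\}=J^+(\mu(c)).\tag{2.1}$$

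Apply Lemma 2.1 to the pairs $(y,\gamma(s))$ with $0<s\le1$. Since $\partial_c\Gamma(\mu(c),x)>0$, the function $\tau$ is given near $\gamma(s)$ by the equation $\Gamma(\mu(\tau(x)),x)=0$. Hence $\tau$ is smooth near $\gamma((0,1])$ and vanishes on $\gamma$. The vector field $L=-\nabla\tau$ is nonzero, null, future directed and tangent to $\gamma$.

The transport operator is the commutator
$$\mathcal T=[P,\tau]=2L-g^{\alpha\beta}\partial_\alpha\partial_\beta\tau+B^\alpha\partial_\alpha\tau.\tag{2.2}$$
We regard an $N$-tuple of sections as a map $\mathbb C^N\to E$, and apply $P$ and $G$ column by column.

**Lemma 2.2.** *Let $z$ be an interior point of $\gamma$, and let $e$ be a smooth frame of $E$ near $z$. Let $\chi\ge0$ be smooth, with $\chi(z)>0$ and sufficiently small support. Then there are $c_1>0$ and a $C^4$ family $v(x,c):\mathbb C^N\to E_x$, defined for $x$ near $p$ and $|c|<c_1$, with the following properties.*

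*(W1) $Pv(x,c)=0$ when $c\le\tau(x)$, and $v(x,\tau(x))=0$.*

*(W2) The map $a(x)=-\partial_cv(x,\tau(x))$ is invertible, and $\mathcal Ta=0$.*

*(W3) For $\varphi\in C_c^\infty(-c_1,c_1)$, the smooth source $f_\varphi=\chi e\int_{-\infty}^{\tau}\varphi(c)\,dc$ satisfies, near $p$,*
$$Gf_\varphi(x)=\int_{c\le\tau(x)}\varphi(c)\,v(x,c)\,dc.$$

*After shrinking the domain, $v(x,c)$ is invertible whenever $c\ne\tau(x)$.*

*Proof.* Choose $z_-$ on $\gamma$ strictly between $y$ and $z$. The arc from $z_-$ to $p$ is an embedded integral curve of $L$. It has a flow-box neighbourhood $\mathcal B$ with coordinates $(s,x')$, in which $L=\partial_s$ and the arc is $[0,s_1]\times\{0\}$. Shrink $\mathcal B$ so that $\mathcal B\cap\{s\ge0\}$ meets $\gamma$ only in this arc. We require $\operatorname{supp}\chi\subset\mathcal B\cap\{0<s<s_1\}$.

In $\mathcal B$, solve the ordinary differential equations
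$$\mathcal Ta_1=\chi e,\qquad\mathcal Ta_{k+1}=-Pa_k,\qquad a_k=0\ \text{ for }s\le0.$$
Then $a_1(p)=\frac12\int\chi(s,0)\,\Theta(s)e(s,0)\,ds$, where $\Theta(s)$ is the invertible solution operator of $\mathcal Ta=0$ from $(s,0)$ to $p$. If the support of $\chi$ is small, this is a positive multiple of a map close to a fixed invertible one. So $a_1(p)$ is invertible.

Let $H_0$ be the Heaviside function, and $H_k(r)=r_+^k/k!$. Since $g(d\tau,d\tau)=0$, for $k\ge1$ and smooth $a$ we have
$$P\big(aH_k(\tau-c)\big)=(\mathcal Ta)H_{k-1}(\tau-c)+(Pa)H_k(\tau-c).$$
Put $u_c=\sum_{k=1}^ma_kH_k(\tau-c)$. Fix $\zeta\in C_c^\infty(\mathcal B)$ equal to $1$ near the arc and near $\operatorname{supp}\chi$. Then
$$P(\zeta u_c)=\chi eH_0(\tau-c)+r_c+[P,\zeta]u_c,\qquad r_c=\zeta(Pa_m)H_m(\tau-c).$$

The last term is supported in $C\cap J^+(\mu(c))$, where $C=\operatorname{supp}(d\zeta)\cap\{s\ge0\}$. The set $C$ is compact and disjoint from $J^+(y)\cap J^-(p)$. Since $\le$ is closed, $C\cap J^+(\mu(c))\cap J^-(x)$ is empty for $(x,c)$ near $(p,0)$. Thus $G[P,\zeta]u_c=0$ on a fixed neighbourhood of $p$ for all small $|c|$.

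By (S4) there is an $l$, independent of $m$, such that $G$ maps $C^l$ sources supported in $\operatorname{supp}\zeta$ boundedly into $C^4$ near $p$. Take $m\ge l+5$. Then $(x,c)\mapsto Gr_c(x)$ is $C^4$. By (2.1) it vanishes for $c>\tau(x)$, so it also vanishes, with its derivatives, at $c=\tau(x)$. Set
$$v(x,c)=\sum_{k=1}^ma_k(x)\frac{(\tau(x)-c)^k}{k!}-Gr_c(x).$$
Near $p$ we obtain $G(\chi eH_0(\tau-c))=v(\cdot,c)H_0(\tau-c)$. This gives (W1) and (W2), with $a=a_1$. Integration against $\varphi$ gives (W3). The last assertion follows from $v=(\tau-c)(a+O(|\tau-c|))$. ∎

Call null covectors $\xi_1,\dots,\xi_m$ at a point a *complete set* if every real symmetric form $h$ with $h(\xi_k,\xi_k)=0$ for all $k$ is a multiple of $g^{-1}$. A complete set spans the cotangent space, as one sees by taking $h$ of rank one.

*Every nonempty open set of null directions contains a complete set.* To see this, work in an orthonormal frame, and suppose that $h$ vanishes at $(1,\omega)$ for an open set of $\omega\in S^{n-1}$. Since $n\ge2$, the sphere is connected, so by analyticity $h$ vanishes for all $\omega$. Comparing $\omega$ with $-\omega$ gives $h^{0i}=0$ and $h^{ij}=-h^{00}\delta^{ij}$. Finitely many directions suffice because the space of forms is finite-dimensional.

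## 3. Matching points

In this section and in Section 5, we assume the hypotheses of Theorem 1 and that $\mathcal R_1=\mathcal R_2$. Write $\mathcal F=C_c^\infty(\mathcal O;E)$. The set $D_j=I_j^+(\mathcal O)=J_j^+(\mathcal O)$ is open and connected, and it contains $\mathcal O$. Also $J_1^+(\Sigma)=J_2^+(\Sigma)$, because future-directed causal curves from $\Sigma$ stay in $\mathcal O$.

The first lemma concerns one spacetime, so we drop the index. Let $Z(p)\subset\mathcal O$ be the support of the vector valued distribution $\mathcal F\ni f\mapsto Gf(p)$.

**Lemma 3.1.** *(a) If $p\in D\setminus\mathcal O$, then $\emptyset\ne\mathcal O\cap\partial J^-(p)\subset Z(p)\subset J^-(p)$.*

*(b) At each $p\in D$, every $1$-jet of a section of $E$ is the jet of some $Gf$ with $f\in\mathcal F$.*

*Proof.* (a) The connected set $\mathcal O$ meets $J^-(p)$. It also contains $\Sigma$, which is disjoint from $J^-(p)$. So it meets $\partial J^-(p)$.

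Given $y_0\in\mathcal O\cap\partial J^-(p)$, choose successive points $y,z$ close to $y_0$ on a null geodesic from $y_0$ to $p$. Lemmas 2.1(a) and 2.2 give sources supported arbitrarily close to $y_0$ with $Gf(p)\ne0$. Hence $y_0\in Z(p)$. The last inclusion is the support property of $G$.

(b) If $p\in\mathcal O$, take $f=Pu$ with $u\in\mathcal F$. Otherwise trivialize $E$ near $p$, and let $\mathcal J$ be the space of jets that are attained. It is finite-dimensional, hence closed.

By (a) and (R1) there is $y\in\mathcal O$ with $(y,p)$ regular. Apply Lemma 2.2 with $z$ near $y$. Letting $\varphi$ tend to the Dirac mass at $c<0$ gives
$$\big(v(p,c)\theta,\ d_xv(p,c)\theta\big)\in\mathcal J,\qquad\theta\in\mathbb C^N.$$
So all values at $p$ are attained. Letting $c\uparrow0$ gives $(0,d\tau(p)\otimes a(p)\theta)\in\mathcal J$. By (R2), the covectors $d\tau(p)$ span $T_p^*M$ as $y$ varies. ∎

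Say that $p_1\in D_1$ and $p_2\in D_2$ *match*, written $p_1\sim p_2$, if there is a linear isomorphism $U:(E_1)_{p_1}\to(E_2)_{p_2}$ with
$$G_2f(p_2)=U\,G_1f(p_1)\qquad\text{for all }f\in\mathcal F.$$
By Lemma 3.1(b), $U$ is unique.

**Lemma 3.2.** *(a) Each $p\in\mathcal O$ matches itself, with $U=I$, and matches no other point.*

*(b) Suppose that $p_1\sim p_2$ and $p_j\notin\mathcal O$. Then there is an open set $B\subset\mathcal O$ such that*
$$Y:=B\cap\partial J_1^-(p_1)=B\cap\partial J_2^-(p_2)\ne\emptyset,$$
*and $(y,p_j)$ is regular in $M_j$ for all $y\in Y$ and $j=1,2$.*

*(c) If $(M_1,g_1)=(M_2,g_2)$, with the same inclusion of $\mathcal O$, then $p_1\sim p_2$ implies $p_1=p_2$. In general, each point has at most one match.*

*(d) If $x_k\sim x_k'$ and $x_k\to p_1\in D_1$, then $x_k'$ converges to some $p_2\in D_2$, and $p_1\sim p_2$. The same holds with the two spacetimes exchanged.*

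*Proof.* (a) The first assertion is the equality $\mathcal R_1=\mathcal R_2$. For the second, take $f=Pu$ with $u\in\mathcal F$ supported close to $p$ and $u(p)\ne0$. Then $G_jf=u$ for both $j$.

(b) We have $Z_1(p_1)=Z_2(p_2)=:Z$. Follow a path in $\mathcal O$ from $\Sigma$ to $J_1^-(p_1)$, and let $y_0$ be its first point in $J_1^-(p_1)\cup J_2^-(p_2)$. Then $y_0$ lies on the boundary of one of these sets. By Lemma 3.1(a) it lies in $Z$, hence in both sets, and hence on both boundaries.

Let $y_+$ be the endpoint of a short future-directed timelike curve in $\mathcal O$ starting at $y_0$. Then $y_+\notin J_j^-(p_j)$ for $j=1,2$. Let $B_0$ be the set of points from which $y_+$ can be reached by a future-directed timelike curve in $\mathcal O$. It is an open neighbourhood of $y_0$.

Suppose $x\in B_0\setminus J_1^-(p_1)$. Such a curve from $x$ misses $J_1^-(p_1)$. It therefore misses $Z$, and so it misses $\partial J_2^-(p_2)$. Since it ends outside $J_2^-(p_2)$, we get $x\notin J_2^-(p_2)$. By symmetry the two causal pasts coincide in $B_0$, and so do their boundaries. Now intersect the two open dense subsets given by (R1).

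(c) By (a) we may assume $p_j\notin\mathcal O$. For $y\in Y$, the geodesics from $y$ to $p_1$ and to $p_2$ both start normal to $Y$, so one contains the other. Suppose, say, that $p_1\le p_2$ and $p_1\ne p_2$, and fix a causal geodesic $\beta$ from $p_1$ to $p_2$.

For each $y'\in Y$ we have $y'\not\ll p_2$. So the geodesic from $y'$ to $p_1$, followed by $\beta$, has no corner. All these geodesics therefore reach $p_1$ in the same direction. This contradicts (R2).

For the general statement, two matches of one point match each other for the pair $(P_2,P_2)$ or $(P_1,P_1)$. The case just proved then applies.

(d) By (a) we may assume $p_1\notin\mathcal O$. For large $k$ we have $x_k\notin J_1^+(\Sigma)$, and so $x_k'\in J_2^-(\Sigma)$ by (a). Choose $\mathbf f\in\mathcal F^N$ with $G_1\mathbf f(p_1)$ invertible. Then $G_2\mathbf f(x_k')\ne0$ for large $k$. So $x_k'$ lies in the compact set $J_2^+(\operatorname{supp}\mathbf f)\cap J_2^-(\Sigma)\subset D_2$.

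Let $p_2$ be a limit point. Pass to the limit in
$$G_2f(x_k')=G_2\mathbf f(x_k')\,\big(G_1\mathbf f(x_k)\big)^{-1}G_1f(x_k).$$
This gives $G_2f(p_2)=UG_1f(p_1)$ for a linear map $U$ independent of $f$. By Lemma 3.1(b), $U$ is onto, so $p_1\sim p_2$. By (c) the limit point is unique. ∎

## 4. Local uniqueness

In this section we work near $0\in\mathbb R^{1+n}$, with two wave operators that have no zeroth order term:
$$P_j=-g_j^{\alpha\beta}\partial_\alpha\partial_\beta+B_j^\alpha\partial_\alpha.$$
Let $t$ be a smooth real function with
$$t(0)=0,\qquad g_1(dt,dt)=g_2(dt,dt)=-1.\tag{4.1}$$

For small $\delta>0$ put
$$\psi=t+\delta^2-|x|^2,\qquad\Lambda=\{\psi\ge0,\ t\le0\},\qquad\|F\|_\sigma^2=\int_\Lambda e^{\sigma t}|F|^2\,dx.$$
The lens $\Lambda$ is compact, lies in $\{|x|\le\delta\}$, and is the closure of its interior. The set $\Lambda\cup\{t>0\}$ is a neighbourhood of $0$. On $\Lambda$, the covector $d\psi$ is $g_1$-timelike and lies in the same cone as $dt$.

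For a real function $\tau$ and a vector or matrix function $W$, write
$$[W]_\tau=|W|+|d\tau\wedge dW|,$$
using Euclidean norms. This measures $W$ and its derivatives tangent to the level sets of $\tau$. On compact sets, $[WA]_\tau\le C[W]_\tau$ for any fixed $C^1$ factor $A$.

**Lemma 4.1.** *The following estimates hold for large $\sigma$, with $C$ independent of $\sigma$. All functions of $x$ are defined near $\{|x|\le\delta\}$.*

*(i) If $w\in C^2$ vanishes on $\{t>0\}$, then $\|w\|_\sigma^2+\|dw\|_\sigma^2\le C\sigma^{-2}\|P_1w\|_\sigma^2$.*

*(ii) Let $\tau$ be smooth, with $g_1(d\tau,d\tau)=0$, $g_1(dt,d\tau)<0$ and $|\tau|<c_0$. Let $w(x,c)$ be $C^2$ for $|c|\le c_0$, and suppose that it vanishes when $t(x)>0$ and $c\le\tau(x)$. Suppose also that $|P_1w(x,c)|\le F(x)$ for $x\in\Lambda$ and $-c_0\le c\le\tau(x)$. Then $W(x)=w(x,\tau(x))$ satisfies*
$$\big\|[W]_\tau\big\|_\sigma^2\le C\sigma^{-1}\|F\|_\sigma^2.$$

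*Proof.* Write $g=g_1$, and let $V=\nabla t$. Consider the energy current
$$J^\alpha[w]=\operatorname{Re}\langle g^{\alpha\beta}\partial_\beta w,Vw\rangle-\tfrac12V^\alpha\big(g^{\beta\gamma}\operatorname{Re}\langle\partial_\beta w,\partial_\gamma w\rangle+|w|^2\big).$$
Direct differentiation gives
$$\partial_\alpha J^\alpha=-\operatorname{Re}\langle P_1w,Vw\rangle+O(|w|^2+|dw|^2).$$

Take an orthonormal coframe with $\theta^0=dt$, and write $dw=w_\alpha\theta^\alpha$. For $0\le\kappa\le1$,
$$J(\theta^0+\kappa\theta^1)=\tfrac12\Big(|w|^2+\sum_\alpha|w_\alpha|^2\Big)-\kappa\operatorname{Re}\langle w_0,w_1\rangle.$$
At $\kappa=1$ this equals $\frac12\big(|w|^2+|w_0-w_1|^2+\sum_{i\ge2}|w_i|^2\big)$. Consequently
$$J(dt)\ge C^{-1}(|w|^2+|dw|^2),\qquad J(d\psi)\ge0,\qquad J(d\tau)\ge C^{-1}[w]_\tau^2.$$
For large $\sigma$ it follows that
$$\partial_\alpha(e^{\sigma t}J^\alpha)\ge e^{\sigma t}\Big(\frac\sigma C\big(|w|^2+|dw|^2\big)-\frac C\sigma|P_1w|^2\Big).\tag{4.2}$$

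Suppose a $C^1$ vector field $X$ vanishes on $\{t>0\}$ and satisfies $X(d\psi)\ge0$ on $\Lambda$. The divergence theorem on $\{\psi\ge0\}$, whose outward conormal is $-d\psi$, then gives $\int_\Lambda\partial_\alpha X^\alpha\le0$. Taking $X=e^{\sigma t}J$ proves (i).

For (ii), take
$$X(x)=e^{\sigma t(x)}\int_{-c_0}^{\tau(x)}J[w(\cdot,c)](x)\,dc.$$
Its divergence is
$$e^{\sigma t}J(d\tau)\big|_{c=\tau(x)}+\int_{-c_0}^{\tau(x)}\partial_\alpha(e^{\sigma t}J^\alpha)\,dc.$$
At $c=\tau(x)$ we have $d\tau\wedge dW=d\tau\wedge d_xw$. So the first term is at least $C^{-1}e^{\sigma t}[W]_\tau^2$. By (4.2), the second is at least $-C\sigma^{-1}e^{\sigma t}F^2$. ∎

For $u\in\mathbb C^N$, let $\ell(u)$ be the real part of its first component.

**Proposition 4.2.** *Assume (4.1), and that the following hold near $0$.*

*(A) For $\alpha=0,\dots,n$ there are smooth $\mathbb C^N$-valued functions $V_j^\alpha$ with $P_jV_j^\alpha=0$ and $\ell(V_j^\alpha)=x^\alpha$. Moreover $V_1^\alpha=V_2^\alpha$ on $\{t>0\}$.*

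*(B) For $k=1,\dots,m$ there are smooth real functions $\tau_j^k$ with $\tau_j^k(0)=0$ and $g_j(d\tau_j^k,d\tau_j^k)=0$. There are also $C^4$ matrix functions $v_j^k(x,c)$, defined near $(0,0)$, that satisfy (W1) and (W2) for $P_j$ and $\tau_j^k$. Whenever $t(x)>0$,*
$$\tau_1^k(x)=\tau_2^k(x),\qquad v_1^k(x,c)=v_2^k(x,c)\quad\text{for }c\le\tau_1^k(x).$$

*(C) We have $g_1(dt,d\tau_1^k)<0$, and the covectors $d\tau_1^k(0)$ form a complete set.*

*Then, for small $\delta$, the coefficients of $P_1$ and $P_2$ agree on $\Lambda$.*

*Proof.* Fix a small $c_0>0$. Take $\delta$ so small that $|\tau_j^k|<c_0$ near $\{|x|\le\delta\}$; it will be decreased finitely many times, independently of $\sigma$. Put
$$h=g_1^{-1}-g_2^{-1},\qquad b=B_1-B_2,\qquad\rho^k=\tau_1^k-\tau_2^k,\qquad w^k=v_1^k-v_2^k.$$
Let $W^k$ and $\widetilde W^k$ be the values of $w^k$ and $\partial_cw^k$ at $c=\tau_1^k(x)$. Define two functions on $\Lambda$:
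$$\mathcal E=|h|+|b|+\sum_k|\rho^k|,\qquad
\mathcal N=\sum_k\big([W^k]_{\tau_1^k}+[\widetilde W^k]_{\tau_1^k}\big)+\sum_\alpha|d(V_1^\alpha-V_2^\alpha)|.$$
We will show that
$$\|\mathcal N\|_\sigma^2\le C\sigma^{-1}\|\mathcal E\|_\sigma^2\qquad\text{and}\qquad\mathcal E\le C\mathcal N\ \text{ pointwise on }\Lambda.\tag{4.3}$$
Taking $\sigma$ large then gives $\mathcal E=0$. We omit the index $k$ where possible.

*Step 1: the integral estimate.* For $c\le\tau_1(x)$,
$$P_1w=-(P_1-P_2)v_2-P_2v_2.$$
The first term and its $c$-derivative are $O(|h|+|b|)$. The functions $P_2v_2$ and $\partial_cP_2v_2$ are Lipschitz in $c$ and vanish for $c\le\tau_2(x)$. So they are $O(|\rho|)$ for $c\le\tau_1(x)$.

Thus Lemma 4.1(ii) applies to $w$ and to $\partial_cw$, with $F=C\mathcal E$. Also
$$P_1(V_1^\alpha-V_2^\alpha)=-(P_1-P_2)V_2^\alpha=O(\mathcal E),$$
so Lemma 4.1(i) controls the last sum in $\mathcal N$. This proves the first half of (4.3).

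*Step 2: phases and amplitudes.* Since $v_j(x,\tau_j(x))=0$,
$$W=-\rho\int_0^1\partial_cv_2(x,\tau_2+s\rho)\,ds,\qquad
\widetilde W=a_2-a_1-\rho\int_0^1\partial_c^2v_2(x,\tau_2+s\rho)\,ds.$$
Both integrals are $C^1$ in $x$. The first equals $-a_2(0)$ at $x=0$, so it is invertible on $\Lambda$ for small $\delta$. Hence
$$[\rho]_{\tau_1}+[a_1-a_2]_{\tau_1}\le C\mathcal N.\tag{4.4}$$

Write $d\tau_2=\kappa\,d\tau_1+\eta$, with $\eta$ Euclidean-orthogonal to $d\tau_1$. By (B) we have $\kappa(0)=1$, so $\frac12\le\kappa\le2$ on $\Lambda$ for small $\delta$. Moreover
$$|\eta|=|d\tau_1\wedge d\rho|\,/\,|d\tau_1|\le C\mathcal N.\tag{4.5}$$

*Step 3: the metric.* The two eikonal equations and (4.5) give
$$0=g_2(d\tau_2,d\tau_2)=\kappa^2g_2(d\tau_1,d\tau_1)+O(\mathcal N)=-\kappa^2h(d\tau_1,d\tau_1)+O(\mathcal N).$$
By (C), the linear map $h\mapsto\big(h(dt,dt),(h(d\tau_1^k,d\tau_1^k))_k\big)$ on symmetric forms is injective at $0$. It is therefore uniformly injective near $0$. Since $h(dt,dt)=0$ by (4.1),
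$$|h|\le C\mathcal N.\tag{4.6}$$

*Step 4: the first order term, modulo real scalars.* Let $\Pi S=S-\frac1N(\operatorname{Re}\operatorname{tr}S)I$. This real-linear projection on matrices kills real multiples of $I$. Write $B(\xi)=B^\alpha\xi_\alpha$.

Multiply the transport equation $\mathcal T_ja_j=0$ on the right by $a_j^{-1}$, and apply $\Pi$. The second derivatives of $\tau_j$ enter (2.2) only through a real scalar, so they drop out:
$$\Pi B_j(d\tau_j)=2\,\Pi\big(g_j(d\tau_j,da_j)\,a_j^{-1}\big).$$
For $j=2$, substitute $d\tau_2=\kappa\,d\tau_1+\eta$, divide by $\kappa$, and use (4.5) and (4.6). This gives
$$\Pi B_2(d\tau_1)=2\,\Pi\big(g_1(d\tau_1,da_2)\,a_2^{-1}\big)+O(\mathcal N).$$
Subtracting from the identity for $j=1$,
$$\Pi b(d\tau_1)=2\,\Pi\Big(g_1\big(d\tau_1,d(a_1-a_2)\big)a_1^{-1}+g_1(d\tau_1,da_2)(a_1^{-1}-a_2^{-1})\Big)+O(\mathcal N).$$

Because $d\tau_1$ is null, $|g_1(d\tau_1,\omega)|\le C|d\tau_1\wedge\omega|$ for every covector $\omega$. So the right side is $O(\mathcal N)$ by (4.4). The covectors $d\tau_1^k$ span, and therefore $|\Pi b^\alpha|\le C\mathcal N$ for each $\alpha$.

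*Step 5: the real scalar part.* Write $b^\alpha=\Pi b^\alpha+r^\alpha I$ with $r^\alpha$ real. Apply $\ell$ to $P_jV_j^\alpha=0$. The second derivatives of $x^\alpha$ vanish, so $\ell(B_j^\beta\partial_\beta V_j^\alpha)=0$. Subtracting these identities gives
$$r^\alpha+\ell\big((\Pi b^\beta)\partial_\beta V_1^\alpha\big)=\ell(b^\beta\partial_\beta V_1^\alpha)=-\ell\big(B_2^\beta\partial_\beta(V_1^\alpha-V_2^\alpha)\big).$$
Hence $|r^\alpha|\le C\mathcal N$. Together with (4.4), (4.6) and Step 4, this proves the second half of (4.3). ∎

## 5. Proof of Theorem 1

**Proposition 5.1.** *Let $p_1\in D_1\setminus\mathcal O$. Let $t$ be smooth near $p_1$, with $t(p_1)=0$ and past-directed timelike gradient. Suppose that every point near $p_1$ with $t>0$ has a match.*

*Then every point $x$ near $p_1$ has a match $\Phi(x)$. Near $p_1$, the map $\Phi$ is a diffeomorphism and the matching isomorphism $U$ is smooth. At $p_1$, the coefficients of $P_1$ are a positive multiple of those of $U^{-1}P_2U$.*

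*Proof.* *Step 1: frames and coordinates.* By Lemma 3.2, $p_1\sim p_2$ for some $p_2\in D_2\setminus\mathcal O$. Each fixed $f\in\mathcal F$ vanishes near $p_1$ and near $p_2$.

Choose $\mathbf f\in\mathcal F^N$ such that $F_1=G_1\mathbf f$ is a frame at $p_1$. Then $F_2=G_2\mathbf f$ is a frame at $p_2$. Put $u_j^f=F_j^{-1}G_jf$. For $x_j$ near $p_j$,
$$x_1\sim x_2\iff u_1^f(x_1)=u_2^f(x_2)\ \text{ for all }f\in\mathcal F,\tag{5.1}$$
and in that case $U=F_2(x_2)F_1(x_1)^{-1}$.

For $f^0,\dots,f^n\in\mathcal F$, set
$$X_j=\big(\ell(u_j^{f^0}),\dots,\ell(u_j^{f^n})\big).$$
By Lemma 3.1(b), for each $j$ some choice of sources makes $dX_j(p_j)$ invertible. On the real line through these two choices, both Jacobians are nonzero polynomials. So one choice works for both $j$. Subtracting linear combinations of the entries of $\mathbf f$, we arrange that $X_1(p_1)=X_2(p_2)=0$.

Use $X_j$ as a chart near $p_j$. Let $\Omega$ be a small ball about $0$, and let $\Omega_j$ be its preimage in this chart. By Lemma 3.2(c),(d) and (5.1), for small $\Omega$:

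$(*)$ If $x_1\sim x_2$, and $x_1\in\Omega_1$ or $x_2\in\Omega_2$, then both inclusions hold and $X_1(x_1)=X_2(x_2)$.

Identify $\Omega_1$ and $\Omega_2$ with $\Omega$. The hypothesis now says that
$$u_1^f=u_2^f\quad\text{on }\Omega\cap\{t>0\},\qquad f\in\mathcal F.\tag{5.2}$$
After shrinking $\Omega$, the operators $F_j^{-1}P_jF_j$ annihilate constants, so they have no zeroth order term. The functions $V_j^\alpha=u_j^{f^\alpha}$ satisfy (A).

*Step 2: common waves.* Take $Y$ from Lemma 3.2(b), a point $y\in Y$, and a short future-directed timelike curve $\mu$ in $\mathcal O$ through $y$. Let $\gamma_j$ and $\tau_j$ be the geodesic and the function associated in Section 2 with $(y,p_j)$ and $\mu$.

Both geodesics start normal to $Y$. So they share an initial segment in $\mathcal O$, ending at some point $z$. Near $(y,z)$, the function $\Gamma$ of Lemma 2.1 is computed from geodesics in $\mathcal O$, and is therefore the same for both spacetimes. Hence $\tau_1=\tau_2$ near $z$.

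We may thus apply Lemma 2.2 in both spacetimes with the *same* sources $f_\varphi\in\mathcal F^N$. Let $v_j$ be the resulting families, multiplied on the left by $F_j^{-1}$. Properties (W1) and (W2) are preserved by a change of frame, and by multiplying the operator by a positive function.

For $x$ near $0$ with $t(x)>0$, (W3) and (5.2) show that the two continuous functions
$$c\longmapsto v_j(x,c)\,H_0(\tau_j(x)-c),\qquad j=1,2,$$
agree. The right endpoint of the support is $\tau_j(x)$. This gives the equalities in (B).

By (R2), finitely many choices of $y\in Y$ make the covectors $d\tau_1^k(0)$ a complete set. Both $\nabla t$ and $\nabla\tau_1^k$ are past directed, so (C) holds.

*Step 3: equality of the operators.* By continuity, $d\tau_1^k(0)=d\tau_2^k(0)$. So $g_2^{-1}(0)$ vanishes on a complete set for $g_1$, and is a multiple of $g_1^{-1}(0)$. The multiple is positive, because both forms have signature $(-,+,\dots,+)$ and $n\ge2$. Thus $dt$ is timelike for both metrics near $0$. Set
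$$\widehat P_j=|g_j(dt,dt)|^{-1}F_j^{-1}P_jF_j.$$
These operators satisfy (4.1). By Proposition 4.2, $\widehat P_1=\widehat P_2$ on a lens $\Lambda$.

*Step 4: equality of all waves.* For any $f\in\mathcal F$,
$$\widehat P_ju_j^f=|g_j(dt,dt)|^{-1}F_j^{-1}f.$$
As a function on $\Omega$, the right side does not depend on $j$. Indeed, $(*)$ and Lemma 3.2(a) give $\Omega_1\cap\mathcal O=\Omega_2\cap\mathcal O$. On this open set $X_1=X_2$, $F_1=F_2$ and $g_1=g_2$, and outside it $f$ vanishes.

Hence $\widehat P_1(u_1^f-u_2^f)=0$ on $\Lambda$. By (5.2) and Lemma 4.1(i), $u_1^f=u_2^f$ on $\Lambda\cup\{t>0\}$. This is a neighbourhood of $0$ that does not depend on $f$.

By (5.1), all points near $p_1$ have matches, with $\Phi=X_2^{-1}\circ X_1$ and $U=(F_2\circ\Phi)F_1^{-1}$. The last assertion is the equality $\widehat P_1=\widehat P_2$ at $0$. ∎

**Proof of Theorem 1.** Assume $\mathcal R_1=\mathcal R_2$. Let $S$ be the closure in $D_1$ of the set of points with no match, and suppose that $S\ne\emptyset$. The set $S$ is disjoint from $\mathcal O$, so it lies in $J_1^-(\Sigma)$. By (S1), $S\cap J_1^+(C)$ is compact for every compact $C\subset D_1$.

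Take $z\in S$, and let $q$ maximize a temporal function on $S\cap J_1^+(z)$. Then $S\cap J_1^+(q)=\{q\}$. Let $\mathcal U\subset D_1$ be a convex normal neighbourhood of $q$. Put $q'=\exp_q(-\varepsilon e)$, with $e$ future-directed timelike. By compactness and the closedness of $\le$, we have $S\cap J_1^+(q')\subset\mathcal U$ for small $\varepsilon>0$.

On $\mathcal U$ define the smooth function
$$\phi(x)=-g_1\big(\exp_{q'}^{-1}x,\ \exp_{q'}^{-1}x\big).$$
Let $p$ maximize $\phi$ on $S\cap J_1^+(q')$. Since $\phi(p)\ge\phi(q)>0$, we have $p\in I_1^+(q')$. By the Gauss lemma, $\nabla\phi(p)$ is past-directed timelike.

No point near $p$ with $\phi>\phi(p)$ belongs to $S$. Proposition 5.1, with $t=\phi-\phi(p)$, shows that every point near $p$ has a match. This contradicts $p\in S$.

So every point of $D_1$ has a match, and by symmetry so does every point of $D_2$. By Lemma 3.2, matching defines a bijection $\Phi:D_1\to D_2$ and fibre isomorphisms $U$, both equal to the identity over $\mathcal O$. If the two spacetimes coincide, then $\Phi=\mathrm{id}$ by Lemma 3.2(c).

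Now apply Proposition 5.1 at each $p\in D_1\setminus\mathcal O$, using a temporal function that vanishes at $p$. It shows that $\Phi$ is a diffeomorphism, that $U$ is smooth, and that $P_1=\lambda U^{-1}P_2U$ pointwise with $\lambda>0$. Comparing principal symbols gives $\Phi^*g_2=\lambda g_1$, so $\lambda$ is smooth. This proves (1.1).

Conversely, suppose that such a gauge equivalence exists. Then $\lambda=1$ on $\mathcal O$, and $\Phi$ preserves time orientation because $D_1$ is connected. For $f\in\mathcal F$, the map $\Phi$ therefore sends $J_1^+(\operatorname{supp}f)$ onto $J_2^+(\operatorname{supp}f)$, which is closed in $M_2$. The extension of $UG_1f$ by zero solves $P_2u=f$ and is supported in this set. So it equals $G_2f$, and $\mathcal R_1=\mathcal R_2$. ∎

## 6. The remaining proofs

**Proof of Theorem 2.** First, each slice $\{\mathsf t=s\}$ with $|s|\ge T$ is a Cauchy surface for $g_2$ too, with future $\{\mathsf t\ge s\}$. Indeed, an inextendible future-directed $g_2$-timelike curve stays outside $K$ near both ends, and there it is $g_1$-timelike. So $\mathsf t$ runs from $-\infty$ to $\infty$ along it. The curve can cross the slice only upward, so it crosses exactly once.

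Assume (i). Theorem 1 applies with $\mathcal O=\mathcal O_K$ and $\Sigma=\{\mathsf t=T\}$. Since $\mathcal O_K\supset\{\mathsf t\le-T\}$, we have $D_1=D_2=M$.

Assume (ii), and let $f\in C_c^\infty(M\setminus K)$. Replace $G_1f$ inside $K$ by a solution of $P_2u=0$ with the same Cauchy data. The result is $C^1$ and piecewise smooth. It solves $P_2u=f$ in distributions and vanishes for $\mathsf t\ll0$. By (S4) it equals $G_2f$, so (i) holds.

Assume (iii), and put $\widehat K=J_1^+(K)\cap J_1^-(K)$. This set is compact and non-separating. We verify (i) for $\widehat K$. By a partition of unity it suffices to treat two kinds of sources.

* If $\operatorname{supp}f$ misses $J_1^-(K)$, then $G_1f$ vanishes near $K$, and so it equals $G_2f$.
* If $\operatorname{supp}f$ misses $J_1^+(K)$, then the advanced solution $G_1^-f$ vanishes near $K$. Put $u_1=G_1f-G_1^-f$, and let $u_2$ solve $P_2u_2=0$ with $u_2=u_1$ for $\mathsf t\le-T$. By (iii), $w=u_2-u_1$ vanishes for $|\mathsf t|\ge T$. Since $P_1w$ is supported in $K$, the function $w=G_1P_1w=G_1^-P_1w$ is supported in $\widehat K$. Finally $P_2(G_1f+w)=P_2(u_2+G_1^-f)=f$, so $G_2f=G_1f+w$.

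For (a), Theorem 1 gives $\Phi=\mathrm{id}$, so $\lambda=1$ and $P_2U=UP_1$. Comparing terms of order one and zero gives
$$dU=A_2U-UA_1,\qquad P_2(U)=UQ_1.$$
If $A_1=A_2$, the first equation is a linear ordinary differential equation along each path, and $I$ solves it. Since $U=I$ on $\mathcal O_K$, we get $U=I$ everywhere. Hence $Q_1=Q_2$.

For (b), pull back by $\Phi$ to get $\Box_{g_1}=\lambda U^{-1}\Box_{\lambda g_1}U$, with $U$ scalar. Applying this to $U^{-1}$ gives $\Box_{g_1}U^{-1}=0$. As $U=1$ in the future of a Cauchy surface, (S4) gives $U=1$. Now
$$\Box_{g_1}=\lambda\Box_{\lambda g_1}=\Box_{g_1}-\tfrac{n-1}2\,g_1(d\log\lambda,d\,\cdot\,).$$
So $\lambda$ is constant, and hence $\lambda=1$. ∎

**Proof of Theorem 3.** We use the following consequence of Tataru's unique continuation theorem [T]; see [KKL, Chapter 3]. Let $\omega\subset X$ be open. A smooth solution of $(\partial_t^2-\Delta_h)w=0$ on $(s-r,s+r)\times X$ that vanishes on $(s-r,s+r)\times\omega$ also vanishes wherever $\operatorname{dist}(x,\omega)<r-|t-s|$.

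As in the previous proof, the slices $\{t=s\}$ with $|s|\ge T$ are Cauchy surfaces for both metrics. Put $\omega=X\setminus\Omega$, and consider the connected open set
$$\mathcal O=\big((-T',\infty)\times\omega\big)\cup\{t>T\}.$$
If $f$ is supported in $\{t>T\}$, then $G_1f=G_2f$.

Let $f$ be supported in $(-T',\infty)\times\omega$. Gluing along the lateral boundary, as in case (ii) above, shows that $w=G_1f-G_2f$ vanishes on $(-T',T')\times\omega$. For $t>T$, the function $w$ solves the unperturbed homogeneous equation. Since $T'-T>2d$, unique continuation shows that $w$ vanishes near the slice $t=(T+T')/2$. It therefore vanishes for all $t>T$. By a partition of unity, $\mathcal R_1=\mathcal R_2$ on $\mathcal O$.

Theorem 1, with $\Sigma=\{t=T+1\}$, gives a gauge equivalence from $D_1$ to $D_2$. Both sets contain $\{t>-T'+d\}$, and $-T'+d<-T$.

In $\{t<-T\}$ the sets $D_1$ and $D_2$ coincide, and $G_1f=G_2f$ for every $f$. So points of $D_1$ in this region match themselves, with $U=I$. The gauge equivalence thus extends by the identity to all of $\mathbb R\times X$. Conclusions (a) and (b) follow as before. ∎

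**Proof of Proposition 4.** On $\mathbb R\times S^n$ with the product metric, take $A=-\frac i2(n-1)\,dt$. Then
$$\Box_g+2A\cdot\nabla=\partial_t^2+i(n-1)\partial_t-\Delta_{S^n}.$$
On spherical harmonics of degree $k$, the frequencies are the distinct integers $k$ and $-(k+n-1)$. So the evolution of Cauchy data over time $2\pi$ is the identity.

Take any nonzero $Q_1\in C_c^\infty((0,2\pi)\times S^n)$. Put $Q_2(t,x)=Q_1(t-2\pi,x)$ and $K=[0,4\pi]\times S^n$. For both potentials, the evolution from $t=0$ to $t=4\pi$ equals the evolution for $Q_1$ from $t=0$ to $t=2\pi$. So the source-to-solution maps outside $K$ agree, although $Q_1\ne Q_2$. ∎
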